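# Almost non-negative scalar curvature and splittings of controlled diameter

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a closed manifold that admits no metric of positive scalar curvature, equipped with a metric of bounded diameter, Ricci curvature bounded below, and almost non-negative scalar curvature. We prove that its fundamental group is virtually nilpotent, and that its universal cover is close to the product of a Euclidean space and a compact space of controlled diameter. If the manifold is aspherical, it is diffeomorphic to an infranilmanifold. This solves the stability problem for scalar curvature rigidity under a lower Ricci curvature bound, with no spin or non-collapsing hypothesis.

## 1. Introduction

If a closed manifold admits no metric of positive scalar curvature, then each of its metrics of non-negative scalar curvature is Ricci-flat, by an argument of Bourguignon (see [KaW]). Its universal cover is then a product $\mathbb R^k\times K$ with $K$ compact, where $k$ is the rank of the fundamental group [CG]. Our main result says that this picture is stable when the Ricci curvature is bounded below, even under collapse.

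For $n\ge2$, let $\mathcal M(n,D,\varepsilon)$ be the class of closed connected Riemannian $n$-manifolds $M$ that admit no metric of positive scalar curvature and satisfy
$$\operatorname{Ric}\ge-(n-1),\qquad \operatorname{diam}(M)\le D,\qquad \int_M \operatorname{Sc}_-\,d\mu\le\varepsilon .$$
Here $\operatorname{Sc}_-=\max\{-\operatorname{Sc},0\}$ and $\mu=\operatorname{vol}/\operatorname{vol}(M)$. The *rank* of a finitely generated virtually nilpotent group is its Hirsch length.

**Theorem 1.** For each $n\ge2$ and $D,\delta>0$ there are $C(n)>0$ and $\varepsilon(n,D,\delta)>0$ with the following property. If $M\in\mathcal M(n,D,\varepsilon)$, then $\pi_1(M)$ is virtually nilpotent of rank $k\le n$. Moreover, with any basepoint, the universal cover $\tilde M$ is $\delta$-close in the pointed Gromov–Hausdorff sense to a product $\mathbb R^k\times K$, where $K$ is a compact $\mathrm{RCD}(0,n-k)$ space (a point if $k=n$) and
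$$\operatorname{diam}(K)\le C(n)\,D .$$

When the rank is maximal, we obtain a scalar curvature version of the almost flat manifold theorem.

**Theorem 2.** For each $n\ge2$ and $D,\delta>0$ there is $\varepsilon>0$ such that the following holds. Suppose $M\in\mathcal M(n,D,\varepsilon)$ is aspherical, or rationally essential, or has $b_1(M)\ge n$. Then $M$ is diffeomorphic to an infranilmanifold and is $\delta$-close in the Gromov–Hausdorff sense to a compact flat orbifold. If $\pi_1(M)$ is nilpotent, the orbifold can be taken to be a flat torus.

### 1.1. Scalar curvature stability

Tori admit no metric of positive scalar curvature [SY, GL], so a torus of non-negative scalar curvature is flat. Gromov asked in what sense this rigidity is stable [Gr2] (see also [So]). Gromov–Hausdorff stability fails without further hypotheses [LNN, KX], and a lower Ricci curvature bound is a natural one to add.

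Under Ricci curvature bounds, stability results for $3$-tori were obtained in [ABK] and [HKMPR]. The strongest result we know is due to Bryden and Xie [BX]. They treat tori of every dimension, assuming also a lower bound on the first stable systole, which excludes collapse. Theorem 2 removes that assumption.

**Corollary 3.** For each $n\ge 2$ and $D,\delta>0$ there is $\varepsilon>0$ such that if $M$ is homeomorphic to the $n$-torus and
$$\operatorname{Ric}\ge-(n-1),\qquad \operatorname{diam}(M)\le D,\qquad \int_M \operatorname{Sc}_-\,d\mu\le\varepsilon ,$$
then $M$ is diffeomorphic to the standard torus and is $\delta$-close to a flat torus of dimension at most $n$.

As far as we know, the problem was open for general manifolds without positive scalar curvature, and even for general aspherical ones. A recent preprint [OAI] shows that aspherical and rationally essential manifolds never admit positive scalar curvature. With that result, this hypothesis becomes automatic in the first two cases of Theorem 2. Our proofs do not use it.

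### 1.2. Proof strategy

Theorem 1 comes from two results. The first is analytic. Covering spaces carry their volume measure, normalized to give mass one to the unit ball around the basepoint.

**Theorem 4.** Let $M_i\in\mathcal M(n,D,\varepsilon_i)$ with $\varepsilon_i\to0$, and let $\hat M_i\to M_i$ be regular covers. Then every pointed measured Gromov–Hausdorff limit of the sequence $\hat M_i$ is an $\mathrm{RCD}(0,n)$ space.

Limits of the universal covers therefore split as $\mathbb R^k\times K$. The second result identifies $k$ and involves no curvature.

**Theorem 5.** Let $(Y_i,p_i)$ be simply connected pointed proper geodesic spaces, and let $G_i\le\operatorname{Iso}(Y_i)$ be discrete groups with $\operatorname{diam}(Y_i/G_i)\le D$. Suppose $(Y_i,p_i)$ converges in the pointed Gromov–Hausdorff sense to $\mathbb R^k\times K$ with $K$ compact. Then for large $i$, the group $G_i$ is virtually nilpotent of rank exactly $k$.

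The proof is built on the idea Zamora used to find non-collapsed covers of tori [Z2]. One lifts a lattice from the limit group to the approximating groups. The lifted lattice might satisfy long relations that are invisible in the limit, and a monodromy argument shows that simple connectedness forbids them.

The groups in [Z2] are free abelian. Nilmanifolds need not have non-collapsed covers of controlled diameter, by a result of Zamora and Zhu recalled there, so we cannot reduce Theorem 1 to a non-collapsed statement. Instead we run Zamora's argument once for each Euclidean direction.

### 1.3. Outline and contents

For Theorem 5, a lifted lattice yields a morphism onto $\mathbb Z$. A second monodromy argument shows that its kernel is again presented by short relations, so we can induct on $k$.

For Theorem 4, suppose Bochner's inequality fails in the limit for a function $f$. We stretch the metric of $M_i$ in the direction of $df\otimes df$, averaged over the deck group. Bochner's formula controls all the error terms, and the new metric is conformal to one of positive scalar curvature.

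Section 2 discusses related work and Section 3 collects the results we quote. Section 4 contains the monodromy arguments and Section 5 the proof of Theorem 4. Theorems 5 and 1 are proved in Section 6, and Theorem 2 and Corollary 3 in Section 7.

## 2. Related results and problems

Under almost non-negative *Ricci* curvature, virtual nilpotency is due to Kapovitch and Wilking [KW], and the case $b_1=n$ goes back to Colding [Co]. For infranilmanifolds in that setting see [HKRX]. In Theorems 1 and 2 the lower Ricci bound is not small compared with the diameter, and only the scalar curvature is almost non-negative.

Theorem 5 has several close relatives. They include the diameter ratio theorem of [KW], the study of almost homogeneous spaces through nilprogressions in [Z1], and the results on ranks of abelian actions in [Z2] and [HHWZ]. We do not claim that its statement is out of reach of those methods, but we give a direct proof.

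The deformation in Section 5 is a quantitative form of Bourguignon's argument. Writing the scalar curvature as a divergence plus first-order terms relative to a background metric is standard (see [LL]).

**Example 6.** Let $\Sigma$ be a closed hyperbolic surface.

- The products $\mathbb S^2_r\times\Sigma$ with $r$ small satisfy the three inequalities defining $\mathcal M(4,D,0)$ for a fixed $D$. So one must exclude manifolds that admit positive scalar curvature.
- The products $\mathbb S^1_r\times\Sigma$ show that $\mu$ cannot be replaced by the unnormalized volume.
- Every nilmanifold has metrics in $\mathcal M(n,D,\varepsilon)$ for all $D,\varepsilon>0$. So "nilpotent" cannot be improved to "abelian".

Our constants $\varepsilon$ come from compactness arguments and are not explicit. We do not address the versions of Gromov's question that drop the Ricci bound and use weaker notions of convergence. The following is an intermediate step.

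**Problem 7.** Does Theorem 1 hold if the lower Ricci curvature bound is replaced by a suitable $L^p$ bound on its negative part, with $p>n/2$?

## 3. Preliminaries

### 3.1. Group theory

A *normed group* is a group $G$ with a function $|\cdot|:G\to[0,\infty)$ such that $|e|=0$, $|g^{-1}|=|g|$, $|gh|\le|g|+|h|$, and all the balls $G(r)=\{g:|g|\le r\}$ are finite. Subgroups carry the restricted norm and quotients the quotient norm. A discrete group of isometries of a pointed proper space is normed by $|g|=d(gp,p)$.

**Definition 8.** A *local morphism* from $G(r)$ to a group is a map $\theta$ with $\theta(ab)=\theta(a)\theta(b)$ whenever $a,b,ab\in G(r)$. Let $U_r(G)$ be the group with generators $g^\sharp$ for $g\in G(r)$, and relations $a^\sharp b^\sharp=(ab)^\sharp$ whenever $a,b,ab\in G(r)$. We say $G$ is *defined at scale $r$* if the natural morphism $U_r(G)\to G$ is an isomorphism.

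In that case $G(r)$ generates $G$, and every local morphism on $G(r)$ extends uniquely to $G$. The next statement is the classical case of the covering space construction in [Z2, Section 4]. It goes back to Macbeath (see [BH, Theorem I.8.10]).

**Theorem 9.** Let $Y$ be a simply connected pointed proper geodesic space and $G\le \operatorname{Iso}(Y)$ a discrete group. Then $G$ is defined at every scale $r>2\operatorname{diam}(Y/G)$.

A finite symmetric set $A$ containing $e$ is an *$L$-approximate group* if $A^2\subset XA$ for a symmetric set $X\subset A^3$ with at most $L$ elements. The following is part of [BGT, Theorem 1.6].

**Theorem 10** (Breuillard–Green–Tao). For each $L$ there is $s$ such that if $A\subset G$ is an $L$-approximate group, there are subgroups $H\lhd\Gamma\le G$ with these properties: $H\subset A^4$, the group $\Gamma/H$ is finitely generated and nilpotent of step at most $s$, and $A$ is covered by $s$ left cosets of $\Gamma$.

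**Lemma 11.** A nilpotent group acting co-compactly by isometries on $\mathbb R^k$ acts by translations.

*Proof.* We may assume that the action is faithful and $k\ge1$. A non-trivial central element has bounded displacement, so it is a translation by some $w\ne0$. The linear part of every element fixes $w$. By induction on $k$, the linear parts are also trivial on $\mathbb R^k/\mathbb Rw$. Being orthogonal, they are trivial. ∎

### 3.2. Gromov–Hausdorff convergence

Along a convergent sequence of pointed proper geodesic spaces, closed groups of isometries subconverge equivariantly, and the quotients converge to the quotient of the limit [FY, Section 3].

Measured limits of complete $n$-manifolds with $\operatorname{Ric}\ge-(n-1)$ are $\mathrm{RCD}(-(n-1),n)$ spaces, and the Dirichlet energies converge in the sense of Mosco [GMS]. Write $P_t$ for the heat flow. It follows that if $u_i\to u$ strongly in $L^2$, then $\Delta^jP_tu_i\to\Delta^jP_tu$ strongly in $L^2$ for all $t>0$ and $j\ge0$ [KS, Theorem 2.4].

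Set
$$\mathcal B(f,\phi)=\int\Big(\tfrac12|\nabla f|^2\Delta\phi-\phi\langle\nabla f,\nabla\Delta f\rangle-\tfrac1n\phi(\Delta f)^2\Big)\,d\mathfrak m .$$

**Theorem 12** ([EKS, AMS]). An $\mathrm{RCD}(-(n-1),n)$ space is $\mathrm{RCD}(0,n)$ provided $\mathcal B(f,\phi)\ge0$ for all $f\in D(\Delta)$ with $\Delta f\in W^{1,2}$ and all non-negative $\phi\in D(\Delta)\cap L^\infty$ with $\Delta\phi\in L^\infty$.

Gigli's splitting theorem [Gi] and the argument of [CG] give the following (see [MW]).

**Theorem 13.** An $\mathrm{RCD}(0,n)$ space with co-compact isometry group is isometric to $\mathbb R^k\times K$, where $k\le n$ and $K$ is a compact $\mathrm{RCD}(0,n-k)$ space, a point if $k=n$.

### 3.3. Smoothing

The next statement combines Perelman's pseudolocality theorem [Pe, 10.1 and 10.2], in the non-compact form of [CTY], with the isoperimetric inequality of [CM]. It is used in this way in [HKRX]. Here $\omega_n$ is the volume of the Euclidean unit ball.

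**Theorem 14.** For each $n$ there are $\eta,r,c,T\in(0,1)$ with the following property. Let $M$ be closed with $\operatorname{Ric}\ge-(n-1)$, and suppose all $r$-balls in $\tilde M$ have volume at least $(1-\eta)\omega_nr^n$. Then the Ricci flow starting at $M$ exists on $[0,T]$, and on $\tilde M$ it satisfies
$$|\operatorname{Rm}|\le 1/t,\qquad \operatorname{vol}_tB_t(x,\sqrt t)\ge c\,t^{n/2}.$$

**Theorem 15** (Gromov–Ruh [Gr1, Ru]). A closed $n$-manifold with $|\sec|\cdot\operatorname{diam}^2\le\varepsilon(n)$ is diffeomorphic to an infranilmanifold. Its fundamental group has a normal nilpotent subgroup of step at most $n$ and index at most $w(n)$.

## 4. Construction of morphisms

This section contains the algebraic part of Theorem 5.

**Definition 16.** A sequence of normed groups $G_i$ *converges* to a Euclidean space $E$ if there are maps $f_i:G_i\to E$ such that:

1. $f_i(gh)-f_i(g)-f_i(h)\to0$ uniformly for $g,h\in G_i(R)$, for each $R$.
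2. $|f_i(g)|-|g|\to0$ uniformly for $g\in G_i(R)$, for each $R$.
3. Every $v\in E$ is the limit of $f_i(g_i)$ for some bounded sequence $g_i\in G_i$.

The sequence is *admissible* if, in addition, $G_i$ is defined at scale $1$ for large $i$.

Let $H_i\le G_i$ be subgroups. After passing to a subsequence, there is a closed subgroup $H\le E$ such that every point of $H$ is the limit of $f_i(h_i)$ for a bounded sequence $h_i\in H_i$, and all accumulation points of such sequences lie in $H$. We call $H$ the *limit* of $H_i$. If $H$ is a linear subspace, then $H_i$ converges to $H$. If the $H_i$ are also normal, then $G_i/H_i$ converges to $H^\perp$, by projecting the value of $f_i$ at a shortest representative.

**Proposition 17.** Let $G_i$ be an admissible sequence of virtually nilpotent groups converging to $E$. Assume there is $s$ such that the $s$-th derived subgroup $G_i^{(s)}$ lies in $G_i(4)$ for all $i$. Then $G_i$ has rank $\dim E$ for large $i$.

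**Example 18.** The groups $\mathbb Z/i^2\mathbb Z$, with the word norm divided by $i$, converge to $\mathbb R$ and have rank zero. They are not admissible, since the relation that makes them finite is long.

We prove the proposition through four lemmas.

**Lemma 19.** If $G_i$ converges to $E$ and $0<r<R$, then $U_r(G_i)\to U_R(G_i)$ is an isomorphism for large $i$.

*Proof.* By iteration we may assume $R\le3r/2$. When $|x^{-1}y|\le r$, write $[x,y]=(x^{-1}y)^\sharp\in U_r(G_i)$. Then $[x,y][y,z]=[x,z]$ whenever all three terms are defined.

Call $u\in G_i(R)$ a *midpoint* of $g\in G_i(R)$ if $|f_i(u)-f_i(g)/2|\le r/100$. For large $i$ midpoints exist, and we set $\sigma(g)=[e,u][u,g]$. Two midpoints $u,u'$ satisfy $|u^{-1}u'|\le r$, so $\sigma(g)$ does not depend on the choice.

Let $a,b,ab\in G_i(R)$ have midpoints $u,v,w$. The points $u,av,w$ are at mutual distance at most $R/2+r/10\le r$. Therefore
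$$\sigma(a)\sigma(b)=[e,u][u,av][av,ab]=[e,u][u,w][w,av][av,ab]=[e,w][w,ab]=\sigma(ab).$$
So $\sigma$ defines a morphism $U_R(G_i)\to U_r(G_i)$. Checking on generators shows that it is inverse to the natural one. ∎

In particular, an admissible sequence is eventually defined at any given scale. To *zoom out* is to multiply the norms and the maps $f_i$ by numbers $\lambda_i\to0$. If $\lambda_i\to0$ slowly enough, a diagonal argument shows that the sequence remains admissible. The limits of finitely many given sequences of subgroups are then replaced by their linear spans.

The next lemma is a discrete form of the covering space construction of [Z2].

**Lemma 20.** Let $G_i$ be admissible, and let $\Gamma_i\le G_i$ have a limit that is $1/2$-dense in $E$. Then for large $i$:

1. $\Gamma_i$ has finite index in $G_i$ and is generated by $\Gamma_i(3)$.
2. Every local morphism $\theta:\Gamma_i(3)\to H$ agrees on $\Gamma_i(1)$ with a morphism $\sigma:\Gamma_i\to H$.

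If the limit of $\Gamma_i$ is $E$, then the sequence $\Gamma_i$ is admissible.

*Proof.* For large $i$ we have $G_i(2)\subset\Gamma_iG_i(1)$. Since $G_i(1)$ generates, induction on word length gives $G_i=\Gamma_iG_i(1)$. So the index is finite.

Choose a representative $c(x)\in G_i(1)$ of each coset $x\in\Gamma_i\backslash G_i$, with $c(\Gamma_i)=e$. For $a\in G_i(1)$ put
$$\kappa(x,a)=c(x)\,a\,c(xa)^{-1}\in\Gamma_i(3).$$
These elements generate $\Gamma_i$, by Schreier's lemma.

Let $a\in G_i(1)$ act on $H\times(\Gamma_i\backslash G_i)$ by
$$(u,x)\cdot a=(u\,\theta(\kappa(x,a)),\,xa).$$
Since $\kappa(x,a)\kappa(xa,b)=\kappa(x,ab)$, this respects the relations of $U_1(G_i)=G_i$. We obtain a right action of $G_i$ that covers the action on cosets and commutes with left multiplication by $H$. The formula $(e,\Gamma_i)\cdot\gamma=(\sigma(\gamma),\Gamma_i)$ then defines the required morphism.

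Suppose the limit is $E$. By Lemma 19, $U_1(\Gamma_i)=U_3(\Gamma_i)$. The natural morphism from this group to $\Gamma_i$ is onto by (1). Applying (2) to $\theta(g)=g^\sharp$ gives it a left inverse. ∎

We now lift a lattice from the limit, as in [Z2]. To detect that it satisfies no long relations, we use an analogue of Poincaré's rotation number.

**Lemma 21.** Let $G_i$ be admissible, and suppose the limit $V$ of $[G_i,G_i]$ is a proper linear subspace of $E$. After passing to a subsequence, there are a unit vector $\nu\in E$ and morphisms $\phi_i:G_i\to\mathbb R$ with infinite cyclic image such that:

1. $\phi_i-\langle f_i,\nu\rangle\to0$ uniformly on $G_i(R)$, for each $R$.
2. The limit of $\ker\phi_i$ spans $\nu^\perp$.

*Proof.* Identify $V^\perp$ with $\mathbb R^b$ using an orthonormal basis $e_1,\dots,e_b$, and put $\rho=b+1$. The groups $A_i=G_i/[G_i,G_i]$, written additively, converge to $\mathbb R^b$ through maps $\bar f_i$. Choose bounded sequences $a_{i,j}\in G_i$ with $f_i(a_{i,j})\to e_j$. Let $\Phi_i:\mathbb Z^b\to A_i$ send $e_j$ to the class of $a_{i,j}$. Then $\bar f_i(\Phi_i(m))\to m$ and $|\Phi_i(m)|\to|m|$ for each fixed $m$. Hence for large $i$ the following hold.

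**(a)** For each $x\in A_i(2\rho)$ we can fix $m(x)\in\mathbb Z^b$ with $|m(x)|\le3\rho$ and $|x-\Phi_i(m(x))|\le\rho$. Take a lattice point nearest to $\bar f_i(x)$.

**(b)** Let $n_0=0,n_1,n_2,\dots\in\mathbb Z^b$ satisfy $|n_{l+1}-n_l|\le9\rho$ and $|\Phi_i(n_l)|\le3\rho$ for all $l$. Then $|n_l|\le4\rho$ for all $l$. Indeed, by induction $|n_{l+1}|\le13\rho$, and on this finite set $|\Phi_i(m)|$ and $|m|$ differ by less than $1$.

For $g\in A_i(\rho)$, define $m_l(g)\in\mathbb Z^b$ and $y_l(g)=lg-\Phi_i(m_l(g))$ recursively by
$$m_0(g)=0,\qquad m_{l+1}(g)=m_l(g)+m\big(y_l(g)+g\big).$$
By (a), each $y_l(g)$ lies in the finite set $A_i(\rho)$, and it determines $y_{l+1}(g)$. So this sequence is eventually periodic, and
$$\psi_i(g)=\lim_{l\to\infty}\frac{m_l(g)}{l}\in\mathbb Q^b$$
exists and has length at most $3\rho$.

If $g,h,g+h\in A_i(\rho)$, then (b) applies to $n_l=m_l(g)+m_l(h)-m_l(g+h)$. So $\psi_i$ is a local morphism. Applying (b) to $n_l=m_l(\Phi_i(e_j))-le_j$ gives $\psi_i(\Phi_i(e_j))=e_j$.

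Since $G_i$ is defined at scale $\rho$, the composition $G_i(\rho)\to A_i(\rho)\to\mathbb Q^b$ extends to $G_i$. The extension factors through a morphism $\psi_i:A_i\to\mathbb Q^b$, which extends the local one and satisfies $\psi_i\circ\Phi_i=\mathrm{id}$.

Fix $R>0$ and $l\in\mathbb N$. For large $i$ and any $g\in A_i(R)$ we can write $lg=\Phi_i(m)+y$ with $|y|\le\rho$ and $|m-l\bar f_i(g)|\le\rho$. Applying $\psi_i$ gives $|\psi_i(g)-\bar f_i(g)|\le4\rho/l$. Thus $\psi_i-\bar f_i\to0$ uniformly on balls.

Let $\nu=e_1$, and let $\phi_i$ be the first coordinate of $\psi_i$, viewed on $G_i$. Its image is a non-trivial finitely generated subgroup of $\mathbb Q$, hence infinite cyclic. We have proved (1), which implies that the limit of $\ker\phi_i$ lies in $\nu^\perp$. This limit contains $V$ and $e_2,\dots,e_b$, which gives (2). ∎

**Lemma 22.** Let $G_i$ be admissible, and let $\phi_i:G_i\to\mathbb R$ be morphisms satisfying (1) of Lemma 21. If the limit of $N_i=\ker\phi_i$ is $\nu^\perp$, then the sequence $N_i$ is admissible.

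*Proof.* Choose a bounded sequence $t=t_i$ with $f_i(t_i)\to\nu$, so that $\phi_i(t_i)\to1$ and $|t_i|\le2$ for large $i$. Put $\Gamma_i=N_i\rtimes\langle t\rangle\le G_i$. By (1), its limit is $\nu^\perp+\mathbb Z\nu$, so Lemma 20 applies to it.

By Lemma 19, for large $i$ we may identify $\tilde N=U_1(N_i)$ with $U_{50}(N_i)$ and $U_{100}(N_i)$. The local morphism $x\mapsto(txt^{-1})^\sharp$ on $N_i(50)$ defines an endomorphism $\tau$ of $\tilde N$. It is invertible, with inverse defined in the same way from $t^{-1}$. Let $\tilde\Gamma=\tilde N\rtimes_\tau\mathbb Z$.

By (1), each element of $\Gamma_i(3)$ is uniquely of the form $xt^m$ with $|m|\le3$ and $x\in N_i(9)$. Set
$$\theta(xt^m)=(x^\sharp,m)\in\tilde\Gamma.$$
For $y\in N_i(9)$ and $|m|\le3$ we have $|t^myt^{-m}|\le21$ and $\tau^m(y^\sharp)=(t^myt^{-m})^\sharp$. It follows that $\theta$ is a local morphism.

Lemma 20 now gives a morphism $\sigma:\Gamma_i\to\tilde\Gamma$ with $\sigma(x)=x^\sharp$ for $x\in N_i(1)$. Hence $\tilde N\to N_i$ is injective. Since $\Gamma_i(3)$ generates $\Gamma_i$, the natural morphism $\tilde\Gamma\to\Gamma_i$ is onto. It respects the projections to $\mathbb Z$, so $\tilde N\to N_i$ is onto as well. ∎

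*Proof of Proposition 17.* It suffices to show that every subsequence has a further subsequence along which the conclusion holds. The hypothesis on derived subgroups survives zooming out and passing to subgroups. We induct on $\dim E$.

If $E=0$, then $G_i(2)=G_i(1)$ for large $i$. So $G_i(1)$ is a finite subgroup, and it generates $G_i$. The rank is zero.

Let $\dim E\ge1$. After zooming out, the limits $V_j$ of $G_i^{(j)}$, for $0\le j\le s$, are linear subspaces. We have $V_0=E$, and $V_s=0$ because it is bounded. Let $j$ be the largest index with $V_j=E$. By Lemma 20, we may replace $G_i$ by its finite-index subgroup $G_i^{(j)}$.

Now Lemma 21 applies. Zoom out again, multiplying $\phi_i$ by $\lambda_i$ too, so that the limit of $N_i=\ker\phi_i$ becomes $\nu^\perp$. By Lemma 22 and induction, $N_i$ has rank $\dim E-1$. Since $G_i/N_i\cong\mathbb Z$, the rank of $G_i$ is $\dim E$. ∎

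## 5. Deformations of the metric

We first show that the Ricci tensor of a manifold in $\mathcal M(n,D,\varepsilon)$ is small in a weak sense. In this section, $C$ denotes constants depending only on $n$, $D$, and the parameters $L$ and $R$ when they appear.

**Proposition 23.** Let $M\in\mathcal M(n,D,\varepsilon)$ with $\varepsilon>0$. Let $h$ be a smooth symmetric $2$-tensor with $|h|\le L$ such that
$$\int_M\big(|\nabla h|^2+|\langle\operatorname{Ric},h\rangle|\big)w^2\,d\mu\le L\int_M(w^2+|\nabla w|^2)\,d\mu\tag{1}$$
for all $w\in C^\infty(M)$. Then
$$\Big|\int_M\langle\operatorname{Ric},h\rangle\,d\mu\Big|\le C\sqrt\varepsilon .$$

*Proof.* Put $Q=\langle\operatorname{Ric},h\rangle$ and $\beta=-\int Q\,d\mu$. Replacing $h$ by $-h$ if needed, assume $\beta\ge0$. Taking $w=1$ in (1) gives $\int|Q|\,d\mu\le L$, so we may assume $\varepsilon$ is small. Put $t=\sqrt\varepsilon$, and define a metric $\bar g$ by
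$$\bar g^{jk}=g^{jk}-t\,h^{jk}.$$

The difference $A$ of the Levi-Civita connections of $\bar g$ and $g$ satisfies $|A|\le Ct|\nabla h|$, and
$$\overline{\operatorname{Ric}}_{jk}=\operatorname{Ric}_{jk}+\nabla_lA^l_{jk}-\nabla_jA^l_{lk}+A^l_{lm}A^m_{jk}-A^l_{jm}A^m_{lk}.$$
Contract with $\bar g^{jk}$ and move this factor inside the derivatives. This gives
$$\overline{\operatorname{Sc}}=\operatorname{Sc}-tQ+\operatorname{div}_gZ+F,\qquad |Z|\le Ct|\nabla h|,\qquad|F|\le Ct^2|\nabla h|^2 .$$
Note that the full curvature tensor of $g$ does not appear.

Let $J=d\operatorname{vol}_{\bar g}/d\operatorname{vol}_g$, so that $|\nabla\log J|\le Ct|\nabla h|$. For $v\in C^\infty(M)$ put $w=J^{1/2}v$. Since $t$ is small,
$$J\,|dv|^2_{\bar g}\ge\tfrac12|\nabla w|^2-Ct^2|\nabla h|^2w^2 .$$
Integration by parts gives
$$\Big|\int w^2\operatorname{div}_gZ\,d\mu\Big|\le\int\big(|\nabla w|^2+Ct^2|\nabla h|^2w^2\big)\,d\mu .$$
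Hence the quadratic form $\mathcal E(v)=\operatorname{vol}_g(M)^{-1}\int(4|dv|_{\bar g}^2+\overline{\operatorname{Sc}}\,v^2)\,d\operatorname{vol}_{\bar g}$ satisfies
$$\mathcal E(v)\ge\int\big(|\nabla w|^2-\operatorname{Sc}_-w^2-tQw^2-Ct^2|\nabla h|^2w^2\big)\,d\mu.\tag{2}$$

Write $w=a+w_0$ with $a$ constant and $\int w_0\,d\mu=0$, and put $y=\|\nabla w\|_{L^2(\mu)}$. The Ricci and diameter bounds give the Sobolev–Poincaré inequality $\|w_0\|_{L^{2n/(n-1)}(\mu)}\le Cy$ [SC]. Since $\operatorname{Sc}_-\le n(n-1)$, we have $\|\operatorname{Sc}_-\|_{L^n(\mu)}\le C\varepsilon^{1/n}$. By Hölder's inequality,
$$\int\operatorname{Sc}_-w^2\,d\mu\le2\varepsilon a^2+C\varepsilon^{1/n}y^2 .$$
By (1) we have $\int|Q|w_0^2\,d\mu\le Cy^2$, and so $\int|Qw_0|\,d\mu\le Cy$ by Cauchy–Schwarz. Thus
$$\int Qw^2\,d\mu\le-\beta a^2+C|a|y+Cy^2,\qquad\int|\nabla h|^2w^2\,d\mu\le C(a^2+y^2).$$

Insert these bounds in (2), and use $Ct|a|y\le y^2/4+C^2t^2a^2$ and $\varepsilon=t^2$. For $\varepsilon$ small we get
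$$\mathcal E(v)\ge\tfrac14y^2+t(\beta-C_0t)\,a^2$$
with $C_0=C_0(n,D,L)$.

If $\beta>C_0t$, then $\mathcal E$ is positive definite. For $n\ge3$ we have $4(n-1)/(n-2)\ge4$, so the conformal Laplacian of $\bar g$ is positive and $\bar g$ is conformal to a metric of positive scalar curvature. For $n=2$, taking $v=1$ gives $\chi(M)>0$. Both contradict $M\in\mathcal M(n,D,\varepsilon)$, so $\beta\le C_0\sqrt\varepsilon$. ∎

Let $\hat M\to M$ be a regular cover, $p\in\hat M$, and $\mathfrak m=\operatorname{vol}/\operatorname{vol}B_1(p)$. The Dirichlet domains of a fiber have volume $\operatorname{vol}(M)$ and lie within distance $D$ of their centers. So by the Bishop–Gromov inequality,
$$\#\{\hat x\in B_R(p):\hat x\mapsto x\}\le C\,\frac{\operatorname{vol}B_1(p)}{\operatorname{vol}(M)}\quad\text{for all }x\in M.\tag{3}$$

**Lemma 24.** Let $M\in\mathcal M(n,D,\varepsilon)$ with $\varepsilon>0$. Let $f,\phi\in C^\infty(\hat M)$, with $\phi$ supported in $B_R(p)$ and with $|\nabla f|$, $|\nabla\Delta f|$, $|\phi|$, $|\nabla\phi|$ all at most $L$. Then
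$$\Big|\int\phi\operatorname{Ric}(\nabla f,\nabla f)\,d\mathfrak m\Big|\le C\sqrt\varepsilon .$$

*Proof.* Put
$$W=|\nabla^2f|^2+\operatorname{Ric}(\nabla f,\nabla f)+(n-1)|\nabla f|^2\ \ge\ |\nabla^2f|^2 .$$
Bochner's formula gives $W\le\frac12\Delta|\nabla f|^2+C$. For a compactly supported Lipschitz function $u$, integration by parts yields
$$\int Wu^2\le2L\int|u||\nabla u||\nabla^2f|+C\int u^2\le\tfrac12\int Wu^2+C\int(u^2+|\nabla u|^2).$$
Let $w\in C^\infty(M)$ have lift $\hat w$. Take $u$ to be $\hat w$ times a cutoff that equals $1$ on $B_R(p)$ and vanishes outside $B_{R+1}(p)$. Using (3), we get
$$\int_{B_R(p)}(1+W)\,\hat w^2\,d\mathfrak m\le C\int_M(w^2+|\nabla w|^2)\,d\mu.\tag{4}$$

The tensor $H=\phi\,df\otimes df$ is supported in $B_R(p)$ and satisfies
$$|H|\le C,\qquad|\nabla H|^2+|\langle\operatorname{Ric},H\rangle|\le C(1+W).$$
For a compactly supported tensor or function $S$ on $\hat M$, define $\pi_*S$ on $M$ by
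$$\pi_*S(x)=\frac{\operatorname{vol}(M)}{\operatorname{vol}B_1(p)}\sum_{\hat x\mapsto x}S(\hat x).$$
For functions, $\int\pi_*S\,d\mu=\int S\,d\mathfrak m$.

Let $h=\pi_*H$. By (3) and Cauchy–Schwarz, $|h|\le C$ and $|\nabla h|^2\le C\pi_*(|\nabla H|^2)$. Also $\langle\operatorname{Ric},h\rangle=\pi_*\langle\operatorname{Ric},H\rangle$. So (4) shows that $h$ satisfies (1) with a controlled constant, and Proposition 23 finishes the proof. ∎

*Proof of Theorem 4.* We may assume $\varepsilon_i>0$. Let $(Y,p,\mathfrak m)$ be the limit. Take $u,v\in C_c(Y)$ with $v\ge0$, and approximate them strongly in $L^2$ by $u_i,v_i\in C_c(\hat M_i)$ with $v_i\ge0$. Fix $s,t>0$ and set
$$f_i=P_tu_i,\qquad\phi_i=P_sv_i,\qquad f=P_tu,\qquad\phi=P_sv .$$

The deck groups are co-compact with quotients of diameter at most $D$, so the $\mathfrak m_i$-measures of all unit balls have a uniform positive lower bound. By the Li–Yau heat kernel bound and the Bakry–Émery gradient estimate, for each positive time the heat flow maps $L^2$ to $L^\infty$, and $L^\infty$ to Lipschitz functions, with bounds independent of $i$. Hence for each $j$, the functions $\Delta^jf_i$ and $\Delta^j\phi_i$ are uniformly bounded and uniformly Lipschitz. They converge strongly in $L^2$ to $\Delta^jf$ and $\Delta^j\phi$.

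The identity
$$2\int\psi\langle\nabla a,\nabla b\rangle=\int(ab\,\Delta\psi-\psi a\,\Delta b-\psi b\,\Delta a)$$
expresses $\mathcal B(f_i,\phi_i)$ and $\mathcal B(f,\phi)$ through integrals of products of three such functions. Therefore $\mathcal B(f_i,\phi_i)\to\mathcal B(f,\phi)$.

Each $\hat M_i$ has bounded geometry, and $f_i,\phi_i$ have Gaussian decay together with their derivatives. So we may integrate Bochner's formula against $\phi_i$. Let $\chi_i:\hat M_i\to[0,1]$ be a smooth cutoff with $|\nabla\chi_i|\le2$, equal to $1$ on $B_R(p_i)$ and supported in $B_{R+1}(p_i)$. Then
$$\mathcal B(f_i,\phi_i)\ge\int\chi_i\phi_i\operatorname{Ric}(\nabla f_i,\nabla f_i)\,d\mathfrak m_i-(n-1)\int_{\hat M_i\setminus B_R(p_i)}\phi_i|\nabla f_i|^2\,d\mathfrak m_i .$$
For fixed $R$, the first integral tends to zero by Lemma 24. The second is at most a constant, independent of $i$ and $R$, times $\|\phi_i\|_{L^2(\hat M_i\setminus B_R(p_i))}$. By strong convergence, this tends to zero as $i\to\infty$ and then $R\to\infty$. Thus $\mathcal B(f,\phi)\ge0$.

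It remains to extend this inequality by density. For $f=P_tu$, the functions $|\nabla f|^2$, $\langle\nabla f,\nabla\Delta f\rangle$ and $(\Delta f)^2$ lie in $L^2$. So $\mathcal B(f,\cdot)$ is continuous in the graph norm of $\Delta$, and the inequality holds for all non-negative $\phi\in D(\Delta)$. If $\phi$ and $\Delta\phi$ are bounded, then $\mathcal B(\cdot,\phi)$ is continuous in the norm $\|f\|_{W^{1,2}}+\|\Delta f\|_{W^{1,2}}$, for which the functions $P_tu$ are dense. Theorem 12 now applies. ∎

## 6. Proof of the splitting theorems

*Proof of Theorem 5.* We may pass to subsequences freely. Multiply the metrics by factors that tend to zero slowly. Then $(Y_i,p_i)\to(\mathbb R^k,0)$, and there are $d_i\to0$ with $\operatorname{diam}(Y_i/G_i)<d_i$.

Let $A_i=G_i(1)$. Choose a maximal subset of $A_i^2$ whose orbit points are at mutual distance greater than $1$. Its size is bounded in terms of $k$, and the corresponding left translates of $A_i$ cover $A_i^2$. So $A_i$ is an $L$-approximate group with $L=L(k)$. Let $H_i\lhd\Gamma_i\le G_i$ and $s$ be given by Theorem 10.

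The set $S_i=G_i(3d_i)$ generates $G_i$, and $S_i^{s}\subset A_i$ for large $i$. The number of left cosets of $\Gamma_i$ met by $S_i^j$ increases strictly with $j$ until all cosets are met. It is at most $s$ for $j=s$, so $G_i=S_i^s\Gamma_i$. Hence $\Gamma_i$ has finite index and $\operatorname{diam}(Y_i/\Gamma_i)\to0$. A finitely generated finite-by-nilpotent group is virtually nilpotent, so $G_i$ is virtually nilpotent.

Let $H\lhd\Gamma\le\operatorname{Iso}(\mathbb R^k)$ be the equivariant limits of $H_i$ and $\Gamma_i$. Then $\Gamma$ is transitive. Since $H_i\subset G_i(4)$, the group $H$ has a bounded orbit and hence a fixed point. Its fixed set is $\Gamma$-invariant, so $H$ is trivial. All $(s+1)$-fold commutators in $\Gamma$ lie in $H$, so $\Gamma$ is nilpotent. By Lemma 11, it consists of translations.

Let $f_i(g)\in\mathbb R^k$ be the image of $gp_i$ under the Gromov–Hausdorff approximation. Since $\Gamma$ is the full translation group, these maps make $\Gamma_i$ converge to $\mathbb R^k$ in the sense of Definition 16. Because $Y_i$ is simply connected, Theorem 9 shows that the sequence is admissible. Finally, $\Gamma_i^{(s)}\subset H_i\subset\Gamma_i(4)$. By Proposition 17, $\Gamma_i$ has rank $k$, and so does $G_i$. ∎

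*Proof of Theorem 1.* Let $\mathcal L(n,D)$ be the class of pointed limits of universal covers of sequences $M_i\in\mathcal M(n,D,\varepsilon_i)$ with $\varepsilon_i\to0$. The limit of the deck groups acts co-compactly on any $Y\in\mathcal L(n,D)$. By Theorems 4 and 13, $Y=\mathbb R^k\times K$ with $k\le n$ and $K$ a compact $\mathrm{RCD}(0,n-k)$ space. By Theorem 5, $\pi_1(M_i)$ is virtually nilpotent of rank $k$ for large $i$.

We claim that $\operatorname{diam}(K)\le C(n)D$. Otherwise there are spaces $\mathbb R^k\times K_j\in\mathcal L(n,D_j)$, with $k$ fixed, such that $\operatorname{diam}(K_j)/D_j\to\infty$. Rescale the $j$-th space by $1/D_j$. Choose a correspondingly rescaled manifold $M_j'$ of diameter at most $1$, whose fundamental group has rank $k$ and whose universal cover is $1/j$-close to that space.

The class of $\mathrm{RCD}(0,n)$ spaces is compact under pointed measured convergence [GMS]. So along a subsequence, $\tilde M_j'$ converges to an $\mathrm{RCD}(0,n)$ space $Y=\mathbb R^k\times Z$, where $Z$ is a non-compact proper geodesic space. The isometry group of $Y$ is co-compact. By Theorems 13 and 5, $Y$ is also isometric to $\mathbb R^k\times K'$ with $K'$ compact.

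Since $Z$ contains a ray, $\mathbb R^k\times[0,\infty)$ embeds isometrically in $\mathbb R^k\times K'$. Passing to asymptotic cones, it embeds isometrically in $\mathbb R^k$, which is absurd. This proves the claim.

If the theorem failed for some $n,D,\delta$, there would be pointed counterexamples with $\varepsilon_i\to0$. By Gromov's compactness theorem, a subsequence of their universal covers would converge to a member of $\mathcal L(n,D)$, contradicting what we have shown. ∎

## 7. Infranilmanifolds

*Proof of Theorem 2.* Let $M_i\in\mathcal M(n,D,\varepsilon_i)$ be as in the statement, with $\varepsilon_i\to0$. It suffices to prove the conclusions along a subsequence.

By Theorem 1, $\pi_1(M_i)$ is virtually nilpotent of rank $k\le n$. The rational homology of such a group vanishes above degree $k$, its first Betti number is at most $k$, and if it is torsion-free its cohomological dimension is $k$. So each of the three hypotheses forces $k=n$. Hence $\tilde M_i\to\mathbb R^n$ for any choice of basepoints.

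By volume convergence [Co], Theorem 14 applies for large $i$ and gives Ricci flows $g_i(t)$ on $[0,T]$. We check that the metrics $g_i(T)$ satisfy our hypotheses again. Subscripts indicate time, and $C$ depends only on $n$ and $D$.

The bound $\operatorname{Sc}\ge-n(n-1)$ is preserved by the flow, so $d\operatorname{vol}_T\le C\,d\operatorname{vol}_0$. The bound $|\operatorname{Rm}|\le1/t$ gives $d_0\le d_T+C$ on $\tilde M_i$ [Pe, Lemma 8.3].

*Diameter.* Let $\gamma$ be a $g_i(0)$-geodesic in $\tilde M_i$ of length at most $D$, starting at $x$. The $g_i(T)$-balls of radius $\sqrt T$ centered on $\gamma$ have volume at least $cT^{n/2}$. They lie in $B_0(x,C)$, whose $g_i(T)$-volume is at most $C$. So a maximal disjoint family of them has at most $C$ members. Their doubles cover the connected set $\gamma$, and therefore $\operatorname{diam}_T(M_i)\le C$.

*Volume.* By (3), the ball $B_T(x,\sqrt T)\subset B_0(x,C)$ projects to $M_i$ with multiplicity at most $C/\operatorname{vol}_0(M_i)$. Thus $\operatorname{vol}_T(M_i)\ge\operatorname{vol}_0(M_i)/C$.

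*Scalar curvature.* Let $u\ge0$ solve $\partial_tu=\Delta_{g_i(t)}u$ with $u(0)=\operatorname{Sc}_-$. By the maximum principle, $\operatorname{Sc}\ge-u$. Moreover,
$$\frac{d}{dt}\int u\,d\operatorname{vol}_t=-\int\operatorname{Sc}\,u\,d\operatorname{vol}_t\le n(n-1)\int u\,d\operatorname{vol}_t .$$
Together with the volume bound, this shows that the average of $\operatorname{Sc}_-$ at time $T$ is at most $C\varepsilon_i$.

After a fixed rescaling, $(M_i,g_i(T))$ therefore lies in $\mathcal M(n,C,C\varepsilon_i)$. The rank is still $n$, so by Theorem 1 the universal covers of these manifolds converge to $\mathbb R^n$. Base them at points where $|\operatorname{Rm}|$ is largest. By Shi's derivative estimates and the volume bound in Theorem 14, a subsequence converges smoothly. So $\sup|\operatorname{Rm}(g_i(T))|\to0$, and by Theorem 15, $M_i$ is diffeomorphic to an infranilmanifold for large $i$.

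Return to the original metrics. Along a subsequence, $\pi_1(M_i)$ converges to a closed group $G\le\operatorname{Iso}(\mathbb R^n)$, and $M_i\to\mathbb R^n/G$. The subgroups given by Theorem 15 have bounded index, so they have coset representatives of bounded displacement. Their limit is a closed normal nilpotent subgroup $\Gamma\le G$ of finite index. It is co-compact, so it consists of translations by Lemma 11.

Thus $\mathbb R^n/G$ is the quotient of the flat torus $\mathbb R^n/\Gamma$ by a finite group of isometries, and so it is a compact flat orbifold. If $\pi_1(M_i)$ is nilpotent, then, being torsion-free of rank $n$, it has step at most $n$. In that case we may take $\Gamma=G$, and the limit is a flat torus. ∎

*Proof of Corollary 3.* A closed smooth manifold homeomorphic to a torus is spin and enlargeable, so it admits no metric of positive scalar curvature [GL]. Hence Theorem 2 applies. An infranilmanifold with abelian fundamental group is a standard torus. ∎

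## References

- [ABK] B. Allen, E. Bryden, D. Kazaras, *Stability of the positive mass theorem and torus rigidity theorems under integral curvature bounds*, arXiv:2210.04340.
- [AMS] L. Ambrosio, A. Mondino, G. Savaré, *Nonlinear diffusion equations and curvature conditions in metric measure spaces*, Mem. Amer. Math. Soc. 262 (2019).
- [BGT] E. Breuillard, B. Green, T. Tao, *The structure of approximate groups*, Publ. Math. IHÉS 116 (2012).
- [BH] M. Bridson, A. Haefliger, *Metric spaces of non-positive curvature*, Springer, 1999.
- [BX] E. Bryden, Z. Xie, *Torus and positive mass stability for metrics with Ricci curvature lower bound*, arXiv:2608.09067.
- [CG] J. Cheeger, D. Gromoll, *The splitting theorem for manifolds of nonnegative Ricci curvature*, J. Differential Geom. 6 (1971).
- [CM] F. Cavalletti, A. Mondino, *Almost Euclidean isoperimetric inequalities in spaces satisfying local Ricci curvature lower bounds*, IMRN (2020).
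- [Co] T. Colding, *Ricci curvature and volume convergence*, Ann. of Math. 145 (1997).
- [CTY] A. Chau, L.-F. Tam, C. Yu, *Pseudolocality for the Ricci flow and applications*, Canad. J. Math. 63 (2011).
- [EKS] M. Erbar, K. Kuwada, K.-T. Sturm, *On the equivalence of the entropic curvature-dimension condition and Bochner's inequality on metric measure spaces*, Invent. Math. 201 (2015).
- [FY] K. Fukaya, T. Yamaguchi, *The fundamental groups of almost nonnegatively curved manifolds*, Ann. of Math. 136 (1992).
- [Gi] N. Gigli, *The splitting theorem in non-smooth context*, arXiv:1302.5555.
- [GL] M. Gromov, H. B. Lawson, *Spin and scalar curvature in the presence of a fundamental group. I*, Ann. of Math. 111 (1980).
- [GMS] N. Gigli, A. Mondino, G. Savaré, *Convergence of pointed non-compact metric measure spaces and stability of Ricci curvature bounds and heat flows*, Proc. London Math. Soc. 111 (2015).
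- [Gr1] M. Gromov, *Almost flat manifolds*, J. Differential Geom. 13 (1978).
- [Gr2] M. Gromov, *Dirac and Plateau billiards in domains with corners*, Cent. Eur. J. Math. 12 (2014).
- [HHWZ] H. Huang, X.-T. Huang, J. Wang, X. Zhu, *Fibrations, the first Betti number, and almost nonnegative Ricci curvature*, arXiv:2605.24380.
- [HKMPR] S. Honda, C. Ketterer, I. Mondello, R. Perales, C. Rigoni, *Gromov–Hausdorff stability of tori under Ricci and integral scalar curvature bounds*, Nonlinear Anal. (2024).
- [HKRX] H. Huang, L. Kong, X. Rong, S. Xu, *Collapsed manifolds with Ricci bounded covering geometry*, Trans. Amer. Math. Soc. 373 (2020).
- [KaW] J. Kazdan, F. Warner, *Prescribing curvatures*, Proc. Sympos. Pure Math. 27 (1975).
- [KS] K. Kuwae, T. Shioya, *Convergence of spectral structures: a functional analytic theory and its applications to spectral geometry*, Comm. Anal. Geom. 11 (2003).
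- [KW] V. Kapovitch, B. Wilking, *Structure of fundamental groups of manifolds with Ricci curvature bounded below*, arXiv:1105.5955.
- [KX] D. Kazaras, K. Xu, *Drawstrings with flexibility in the Geroch conjecture*, arXiv:2309.03756.
- [LL] D. Lee, P. LeFloch, *The positive mass theorem for manifolds with distributional curvature*, Comm. Math. Phys. 339 (2015).
- [LNN] M.-C. Lee, A. Naber, R. Neumayer, *$d_p$-convergence and $\epsilon$-regularity theorems for entropy and scalar curvature lower bounds*, Geom. Topol. 27 (2023).
- [MW] A. Mondino, G. Wei, *On the universal cover and the fundamental group of an $RCD^*(K,N)$-space*, J. Reine Angew. Math. 753 (2019).
- [OAI] OpenAI, *Positive scalar curvature forces rational inessentiality*, preprint, github.com/openai/math, 2026.
- [Pe] G. Perelman, *The entropy formula for the Ricci flow and its geometric applications*, arXiv:math/0211159.
- [Ru] E. Ruh, *Almost flat manifolds*, J. Differential Geom. 17 (1982).
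- [SC] L. Saloff-Coste, *Aspects of Sobolev-type inequalities*, Cambridge Univ. Press, 2002.
- [So] C. Sormani, *Conjectures on convergence and scalar curvature*, arXiv:2103.10093.
- [SY] R. Schoen, S.-T. Yau, *On the structure of manifolds with positive scalar curvature*, Manuscripta Math. 28 (1979).
- [Z1] S. Zamora, *Limits of almost homogeneous spaces and their fundamental groups*, Groups Geom. Dyn. 18 (2024).
- [Z2] S. Zamora, *Torus covers with controlled volume and diameter*, arXiv:2506.00763.
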